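\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{proposition*}{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\bt}{{\boldsymbol{\theta}}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\hol}{hol}

\begin{document}

\title[Classification of irrationally indifferent germs]{The classification problem for holomorphic germs with an irrationally indifferent fixed point}
\author{Claude}
\date{Autonomous unpublished manuscript}

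\begin{abstract}
Invertible holomorphic germs in one variable have been classified, both holomorphically and topologically, except when the multiplier is $e^{2\pi i\alpha}$ for an irrational $\alpha$ that violates the Brjuno condition. We prove that for every such $\alpha$ neither problem admits Borel complete invariants given by countable structures, or by the orbits of any Polish group action. The same follows for the orbital holomorphic classification of the corresponding saddles in $\C^2$. We also show that quasiconformal conjugacy of these germs is a complete $K_\sigma$ equivalence relation, and that holomorphic conjugacy is strictly simpler. Like Hartz and Lupini in their work on multiplier algebras, we construct families indexed by sequences in which conjugacy depends only on the asymptotic behavior of the sequence.
\end{abstract}

\maketitle

\section{Introduction}

Let $\alpha$ be an irrational number, and let $\G_\alpha$ be the set of convergent power series
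\[
f(z)=e^{2\pi i\alpha}z+a_2z^2+a_3z^3+\cdots,
\]
regarded as germs at $0\in\C$. Two germs $f$ and $g$ are \emph{topologically conjugate} if $h\circ f=g\circ h$ near $0$ for some homeomorphism $h$ between neighborhoods of $0$ with $h(0)=0$. They are \emph{quasiconformally} or \emph{holomorphically conjugate} if $h$ can be chosen quasiconformal or holomorphic. One calls $\alpha$ a \emph{Brjuno number} if the denominators $q_n$ of its continued fraction convergents satisfy $\sum_n q_n^{-1}\log q_{n+1}<\infty$.

Classifying germs up to conjugacy is one of the oldest problems in holomorphic dynamics; see \cite{milnor}. An invertible germ with $|f'(0)|\ne1$ is linearizable, by Koenigs' theorem. When $f'(0)$ is a root of unity, the topological classification can be found in \cite{camacho}, and the holomorphic one is due to \'Ecalle and Voronin \cite{ecalle,voronin}. When $\alpha$ is a Brjuno number, $\G_\alpha$ is a single holomorphic conjugacy class \cite{brjuno}.

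In the remaining case both classification problems have been open; we refer to \cite{abate} for a survey. Yoccoz \cite{yoccoz} proved that, if $\alpha$ is not a Brjuno number, then $\G_\alpha$ contains germs with cycles arbitrarily close to $0$, and consists of continuum many holomorphic conjugacy classes. P\'erez-Marco \cite{perezmarco} refined Yoccoz's construction so as to control the periodic orbits. Biswas \cite{biswas} showed that a germ with repelling cycles converging to $0$ has an infinite-dimensional family of quasiconformal deformations, no two of which are holomorphically conjugate. The abundance of classes does not by itself preclude a classification, since the \'Ecalle--Voronin moduli space is infinite-dimensional as well.

We give a negative solution to both problems, in the sense of Borel complexity theory.

\begin{theorem}\label{thm:main}
Suppose that the irrational number $\alpha$ is not a Brjuno number. There is a continuous map $x\mapsto f_x$ from $(2^\N)^\N$ to $\G_\alpha$ for which the following are equivalent:
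\begin{enumerate}
\item $x_n=y_n$ for all but finitely many $n$;
\item $f_x$ and $f_y$ are holomorphically conjugate;
\item $f_x$ and $f_y$ are topologically conjugate.
\end{enumerate}
Consequently, no equivalence relation on $\G_\alpha$ lying between holomorphic and topological conjugacy is Borel reducible to the orbit equivalence relation of a Polish group action. In particular, none is classifiable by countable structures.
\end{theorem}

Thus the Brjuno condition separates the rotation numbers for which classification is trivial from those for which it is impossible by such invariants. The theorem excludes, among others, invariants of the \'Ecalle--Voronin kind, which are sequences of complex numbers modulo the action of a Lie group. By passing to holonomy we get the same conclusion for saddles of holomorphic vector fields (Corollary \ref{cor:saddles}).

For quasiconformal conjugacy we can identify the complexity exactly, and compare it with that of holomorphic conjugacy.

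\begin{theorem}\label{thm:qc}
If the irrational number $\alpha$ is not a Brjuno number, then quasiconformal conjugacy on $\G_\alpha$ is a complete $K_\sigma$ equivalence relation.
\end{theorem}

\begin{theorem}\label{thm:strict}
Holomorphic conjugacy on $\G_\alpha$ is a $K_\sigma$ equivalence relation that is not complete. Hence, if $\alpha$ is not a Brjuno number, it lies strictly below quasiconformal conjugacy with respect to Borel reducibility.
\end{theorem}

We do not determine the exact complexity of holomorphic or of topological conjugacy. Nonclassification theorems are known for measure-preserving transformations \cite{fw}, for diffeomorphisms and homeomorphisms of manifolds \cite{fg,peng}, and for complex manifolds \cite{hk}. We are not aware of an earlier one for holomorphic germs. The difficulty specific to this setting is the identity theorem, which forbids changing a germ in one region while leaving it alone in another.

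Our families have a parallel in the work of Hartz and Lupini \cite{hl}. They exhibit multiplier algebras indexed by sequences of weights, such that two algebras are isomorphic exactly when the weights have the same growth. They then analyze this relation by a Baire category argument for groupoids. Here the weights are the multipliers of a sequence of cycles converging to $0$. In one family, holomorphic and topological conjugacy both record exactly the tail of this sequence. In another, quasiconformal conjugacy records exactly the growth of the rates of attraction. Their turbulence theorem for Polish groupoids applies to the second family (Corollary \ref{cor:turbulence}), and a variant of the main lemma in its proof gives Theorem \ref{thm:strict}.

The dynamical tools also have precedents. The tower of inverse renormalizations, and the way in which the Brjuno sum produces small cycles, are due to Yoccoz \cite{yoccoz}. The idea of controlling the cycles one level at a time is P\'erez-Marco's \cite{perezmarco}. Gluing at both ends of a cylinder is familiar from unfoldings of parabolic points \cite{mrr}. We carry out the construction in full, because we need it to depend continuously on infinitely many parameters, and to be unaffected up to conjugacy by any finitely many of them. The deformations used for Theorem \ref{thm:qc} are similar to those of \cite{biswas}, except that their dilatation has to be unbounded.

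Section \ref{sec:borel} collects what we need about Borel reducibility. In Section \ref{sec:cycles} we reduce Theorem \ref{thm:main} to the existence of germs with prescribed small cycles, which are built in Section \ref{sec:renorm}. Theorems \ref{thm:qc} and \ref{thm:strict} are proved in Sections \ref{sec:growth} and \ref{sec:local}. The appendix checks that holomorphic and quasiconformal conjugacy are $K_\sigma$.

\section{Borel complexity theory}\label{sec:borel}

Let $E$ and $F$ be equivalence relations on standard Borel spaces $X$ and $Y$. Then $E$ is \emph{Borel reducible} to $F$ if some Borel map $\varphi\colon X\to Y$ satisfies $xEx'\Leftrightarrow\varphi(x)F\varphi(x')$. A relation is \emph{classifiable by countable structures} if it is Borel reducible to isomorphism of the countable structures in some countable language. The latter is the orbit equivalence relation of an action of the Polish group $S_\infty$ of permutations of $\N$. General references are \cite{gao,hjorth,kechris}.

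We write $D_r=\{z\in\C:|z|<r\}$, and we give $\G_\alpha$ the topology of coefficientwise convergence. It is the union of the compact sets
\[
\mathcal K_m=\{f\in\G_\alpha:|a_n|\le m^n\text{ for all }n\ge2\},\qquad m\ge1.
\]
Hence it is a Borel subset of $\C^\N$, and a standard Borel space.

Two benchmarks will be used. The first is the relation $E_1$ of eventual equality of sequences in $(2^\N)^\N$.

\begin{fact}[Kechris--Louveau \cite{kl}]\label{fact:kl}
The relation $E_1$ is not Borel reducible to the orbit equivalence relation of any Borel action of a Polish group.
\end{fact}

An equivalence relation on a separable metrizable space is $K_\sigma$ if it is a countable union of compact sets. It is \emph{complete} $K_\sigma$ if, moreover, every $K_\sigma$ equivalence relation is Borel reducible to it. It makes no difference to consider only compact spaces here, since one can embed the space in the Hilbert cube and adjoin the diagonal.

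\begin{fact}[Rosendal \cite{rosendal}]\label{fact:rosendal}
The relation $\sup_k|x_k-y_k|<\infty$ on $\prod_{k\ge1}\{0,\dots,k-1\}$ is complete $K_\sigma$.
\end{fact}

\section{Germs and their small cycles}\label{sec:cycles}

Until the end of Section \ref{sec:growth} we fix an irrational $\alpha\in(0,1)$ that is not a Brjuno number. Put
\[
\alpha_0=\alpha,\qquad L_n=1/\alpha_n,\qquad \alpha_{n+1}=L_n-\lfloor L_n\rfloor,\qquad \beta_n=\alpha_0\cdots\alpha_{n-1},
\]
with $\beta_0=1$. We have $\alpha_n\alpha_{n+1}<1/2$, so $\beta_n\le2^{-\lfloor n/2\rfloor}$. The failure of the Brjuno condition is equivalent to
\begin{equation}\label{eq:brjuno}
\sum_n\beta_n\log L_n=\infty;
\end{equation}
see \cite{yoccoz}. A \emph{cycle} of a map $g$ is a periodic orbit. If its period is $q$, its \emph{return germ} is the germ of $g^q$ at any of its points. We call a sequence $\bt=(\theta_n)$ of complex numbers \emph{admissible} if $L_n+\theta_n\notin\Q$ for all $n$.

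\begin{proposition}\label{prop:family}
There are $\varepsilon,r>0$, an infinite set $N\subset\N$ with $L_n>2$ for $n\in N$, and a continuous map $\bt\mapsto g_\bt$ from $(\overline{D_\varepsilon})^\N$ to $\G_\alpha$ such that:
\begin{enumerate}
\item each $g_\bt$ is univalent on $D_r$;
\item if $\bt$ and $\bt'$ are eventually equal, then $g_\bt$ and $g_{\bt'}$ are holomorphically conjugate.
\end{enumerate}
For admissible $\bt$, the cycles of $g_\bt$ contained in $D_r\setminus\{0\}$ can be listed as $C_n(\bt)$, where $n$ ranges over a subset of $\N$ containing $N$, in such a way that:
\begin{enumerate}
\setcounter{enumi}{2}
\item the return germ of $C_n(\bt)$ is holomorphically conjugate to multiplication by
\[
\exp\bigl((-1)^{n+1}2\pi i/(L_n+\theta_n)\bigr);
\]
\item $\max\{|z|:z\in C_n(\bt)\}\to0$ as $n\to\infty$ in $N$;
\item if $m,n\in N$ are distinct and $\bt,\bt'$ are admissible, then $C_m(\bt)$ and $C_n(\bt')$ have different periods.
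\end{enumerate}
\end{proposition}

We postpone the proof to Section \ref{sec:renorm}, and first derive the main theorem.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose a Cantor set $\Theta\subset[0,\varepsilon]$ disjoint from the countable field $\Q(\alpha)$, and identify $(2^\N)^\N$ with $\Theta^N$. Extend each $x\in\Theta^N$ by $x_n=0$ for $n\notin N$. The resulting sequence is admissible, and we set $f_x=g_x$. Then (1) implies (2) by Proposition \ref{prop:family}, and (2) trivially implies (3).

Suppose that $h$ is a topological conjugacy from $f_x$ to $f_y$. For large $n\in N$ the cycle $C_n(x)$ is so close to $0$ that $h$ carries it to a cycle $C_m(y)$ of the same period. The two return germs are topologically conjugate, and in suitable coordinates both are irrational rotations. A conjugacy between such rotations maps orbit closures to orbit closures, that is, circles to circles. It therefore preserves the rotation number up to sign, and
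\[
\frac1{L_n+x_n}\equiv\pm\frac1{L_m+y_m}\pmod1.
\]
The left side does not belong to $\Q(\alpha)$, so $m\in N$. Comparing periods gives $m=n$. Now both fractions lie in $(0,1/2)$, whence $x_n=y_n$. This proves (1).

The map $x\mapsto f_x$ thus reduces $E_1$ to every equivalence relation between holomorphic and topological conjugacy, and Fact \ref{fact:kl} applies.
\end{proof}

Let $\mathcal S_\alpha$ be the set of germs of holomorphic vector fields at $0\in\C^2$ of the form
\[
z_1\partial_{z_1}-\alpha z_2\bigl(1+a(z_1,z_2)\bigr)\partial_{z_2},\qquad a(0,0)=0,
\]
parametrized by the Taylor coefficients of $a$. Two such fields are \emph{orbitally equivalent} if a germ of biholomorphism takes one to a nowhere vanishing multiple of the other. The holonomy of the $z_1$-axis along a clockwise loop belongs to $\G_\alpha$. By theorems of Mattei--Moussu \cite{mm} and P\'erez-Marco--Yoccoz \cite{pmy}, it induces a bijection between the orbital equivalence classes in $\mathcal S_\alpha$ and the holomorphic conjugacy classes in $\G_\alpha$.

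\begin{corollary}\label{cor:saddles}
Orbital equivalence on $\mathcal S_\alpha$ is not Borel reducible to the orbit equivalence relation of any Polish group action.
\end{corollary}

\begin{proof}
Let $Y\subset\mathcal S_\alpha$ be the compact set of fields for which $a$ is holomorphic and bounded by $1/2$ on $D_2\times D_2$. By rescaling, $Y$ meets every class. The holonomy on the transversal $\{z_1=1\}$ defines a continuous map $\hol\colon Y\to\G_\alpha$. By the appendix, the set of $(f,v)\in\G_\alpha\times Y$ with $f$ holomorphically conjugate to $\hol(v)$ is $K_\sigma$. It projects onto $\G_\alpha$, so it has a Borel uniformization \cite[Theorem 18.18]{kechris}. This uniformization reduces holomorphic conjugacy to orbital equivalence.
\end{proof}

\section{Inverse renormalization}\label{sec:renorm}

This section contains the proof of Proposition \ref{prop:family}. For the basic theory of quasiconformal maps we refer to \cite{lv,bf}. A quasiconformal homeomorphism of the Riemann sphere $\widehat\C$ is \emph{normalized} if it fixes $0,1,\infty$. The normalized $K$-quasiconformal maps form a compact family. Every Beltrami coefficient $\nu$ with $\|\nu\|_\infty<1$ belongs to a unique normalized map, whose values depend holomorphically on $\nu$ \cite{ab}. We also need the following form of the Teichm\"uller--Wittich--Belinskii theorem.

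\begin{fact}\label{fact:twb}
Let $\psi$ be normalized, with Beltrami coefficient $\nu$ satisfying $\|\nu\|_\infty\le1/3$ and $\int_{D_1}|\nu(\zeta)||\zeta|^{-2}\,dA\le M$. Then $\psi(\zeta)/\zeta$ has a finite nonzero limit at $0$. Moreover $|\psi(\zeta)|\le M'|\zeta|$ for $|\zeta|\le1$, where $M'$ depends only on $M$.
\end{fact}

The first assertion is in \cite[Section V.6]{lv}. For the second, the length--area estimate used there shows that the image of $\{t<|\zeta|<1\}$ has modulus at least $\log(1/t)-3M/2\pi$. This modulus is at most $\log(\max_{|\zeta|=1}|\psi|/\min_{|\zeta|=t}|\psi|)$. It remains to note that $\psi(1)=1$, and that the ratio of the maximum to the minimum of $|\psi|$ on a circle about $0$ is bounded by an absolute constant.

Let $\mathcal B$ be the Banach space of bounded holomorphic functions on $D_1$ that vanish at $0$, and put $\eta=1/100$. The next lemma is one step of the construction. It produces a map $g$ whose first return map near $0$ is the inverse of a given map $f$, and which has a second fixed point with adjustable multiplier.

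\begin{lemma}\label{lem:step}
There are absolute constants $\varepsilon,r\in(0,1)$ and $C\ge1$ with the following property. Let $L>1$, $u\in\mathcal B$ and $\theta\in\C$, where $\|u\|,|\theta|<2\varepsilon$, and put
\[
f(\xi)=\xi\exp\bigl(2\pi i(L+u(\xi))\bigr).
\]
One can associate with these data a homeomorphism $g=g_{L,u,\theta}$ of $\widehat\C$, fixing $0$ and a point $\sigma\ne0$, so that the following hold.
\begin{enumerate}
\item[(a)] The map $g$ is holomorphic on $D_r$, and $g'(0)=e^{2\pi i/L}$. For $z\in D_r$, the value $g(z)$ is holomorphic along complex lines in the variable $(u,\theta)$.
\item[(b)] We have $|\sigma|\le C/L$. The germ of $g$ at $\sigma$ is holomorphically conjugate to multiplication by $\exp(-2\pi i/(L+\theta))$.
\item[(c)] Every cycle $\Gamma$ of $f$ in $\{0<|\xi|<e^{-2\pi}\}$ determines a cycle $\Gamma^\sharp$ of $g$ in $\widehat\C\setminus\{0,\sigma\}$. Their periods $p$ and $q$ satisfy $|q-pL|\le\eta p$. If $\Gamma^\sharp\subset D_r$, then its return germ is holomorphically conjugate to the inverse of that of $\Gamma$. If $|\xi|\le e^{-s}$ on $\Gamma$ and $s\ge L+2\pi$, then $|z|\le CL^{-1}e^{-s/L}$ on $\Gamma^\sharp$.
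\item[(d)] If $L+\theta\notin\Q$, then every cycle of $g$ in $D_r\setminus\{0,\sigma\}$ has the form $\Gamma^\sharp$.
\item[(e)] For fixed $L$, the holomorphic conjugacy class of the germ of $g$ at $0$ depends only on that of $f$. In particular, it does not depend on $\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a smooth function $\chi\colon\R\to[0,1]$ equal to $0$ on $(-\infty,1/2]$ and to $1$ on $[1,\infty)$. Define
\[
U(w)=\chi(\im w)\,u(e^{2\pi iw})+\chi(-\im w)\,\theta,
\]
where the first term is $0$ for $\im w\le1/2$. By the Schwarz lemma and the Cauchy estimates, we can choose $\varepsilon$ so that
\[
|U(w)|\le\eta\min(1,e^{-\im w}),\qquad\|DU(w)\|\le\eta e^{-|\im w|}.
\]
Put $T(w)=w+1$ and $\Phi(w)=w+L+U(w)$. Then $\Phi$ is a bi-Lipschitz diffeomorphism of $\C$ commuting with $T$. On $\{\im w>1\}$ it is a lift of $f$ under $\xi=e^{2\pi iw}$. On $\{\im w<-1\}$ it is the translation by $L+\theta$. The map $g$ will be induced by $T$ on the quotient of $\C$ by $\Phi$.

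\emph{Construction of $g$.} Since $\Phi$ increases real parts by at least $1-\eta$, the closed region $\Sigma$ between $i\R$ and $\Phi(i\R)$ is a fundamental domain for $\Phi$. For $W=x+iy$ in the strip $S=\{0\le x\le L\}$ put
\[
Q(W)=W+\frac xL\,U(iy).
\]
The last term is $2\eta$-Lipschitz, and $Q(L+iy)=\Phi(iy)$. Thus $Q$ maps $S$ homeomorphically onto $\Sigma$. The rule $Q(W+L)=\Phi(Q(W))$ extends it to a locally bi-Lipschitz homeomorphism of $\C$, with $|Q(W)-W|\le(|k|+1)\eta$ on $S+kL$.

Let $\mu$ be the $L$-periodic function that agrees on $S$ with the Beltrami coefficient of $Q$. Differentiating $Q$ gives
\begin{equation}\label{eq:mu}
|\mu(x+iy)|\le2\eta e^{-|y|}+\frac\eta L\,\mathbf 1_{\{y<0\}}.
\end{equation}
The map
\[
\tau(W)=\frac1{L(e^{-2\pi iW/L}-1)}
\]
identifies $\C/L\Z$ with $\widehat\C\setminus\{0,-1/L\}$, sending the upper end to $0$ and the lower end to $-1/L$. Since $L>1$,
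\begin{equation}\label{eq:tau}
|1/\tau(W)|\le e^{2\pi|W|}-1.
\end{equation}
Let $\psi$ be the normalized map with Beltrami coefficient $\nu=\tau_*\mu$. It is $2$-quasiconformal. Put
\[
\sigma=\psi(-1/L),\qquad\Pi=\psi\circ\tau\circ Q^{-1}.
\]
Then $\Pi\colon\C\to\widehat\C\setminus\{0,\sigma\}$ is a locally quasiconformal covering map, its deck group is generated by $\Phi$, and it is conformal in the interior of $\Sigma$. Define $g$ by
\[
g\circ\Pi=\Pi\circ T.
\]
As $Q^{-1}TQ$ moves points by a bounded amount, $g$ extends to a homeomorphism of $\widehat\C$ fixing $0$ and $\sigma$.

\emph{Distortion of $\psi$.} In this paragraph the implied constants are absolute. For $|x|\le L/2$, the quantity
\[
\left|\frac{\tau'(W)}{\tau(W)}\right|=\frac{2\pi}{L\,|1-e^{2\pi iW/L}|}
\]
is $O(1/|W|)$ when $y\le0$, and $O(1/|W|+1/L)$ when $y\ge0$. By \eqref{eq:tau}, $|\tau(W)|\le1$ implies $|W|\ge1/10$. Therefore \eqref{eq:mu} yields
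\[
\int_{D_1}\frac{|\nu|}{|\zeta|^2}\,dA\lesssim\int_{-L/2}^{L/2}\int_\R\left(\frac{e^{-|y|}}{1+x^2}+\frac{e^{-|y|}}{L^2}+\frac1{L(1+y^2)}\right)dy\,dx\lesssim1.
\]
By Fact \ref{fact:twb}, $\psi(\zeta)/\zeta$ has a finite nonzero limit at $0$, and
\begin{equation}\label{eq:psi}
|\psi(\zeta)|\le C_0|\zeta|\qquad(|\zeta|\le1)
\end{equation}
for an absolute constant $C_0\ge1$. We take $C=2eC_0$.

\emph{Proof of} (a). Choose $r\in(0,1)$ such that the image of $D_{e^{-16\pi}}$ under every normalized $2$-quasiconformal map contains $D_r$. If $|w|\le7$, then $w\in\Phi^k(\Sigma)$ for some $|k|\le8$, so $|Q^{-1}(w)|<8$. By \eqref{eq:tau},
\begin{equation}\label{eq:hole}
\Pi(w)\notin D_r\qquad\text{whenever }|w|\le7.
\end{equation}
Consider the open set
\[
V=\{w:-1<\re w<L+2,\ |w|>5,\ |w-L|>5\}.
\]
A point of $V$ outside the interior of $\Sigma$ has $|\im w|>4$. At most three applications of $\Phi^{\pm1}$ bring it into $\Sigma$, and all of them take place where $\Phi$ is holomorphic. Since $\Pi\circ\Phi=\Pi$, the Beltrami coefficient of $\Pi$ vanishes almost everywhere on $V$. Moreover $\Pi^{-1}(\infty)=L\Z$ is disjoint from $V$. Hence $\Pi$ is holomorphic and locally injective on $V$.

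Let $z\in D_r\setminus\{0,\sigma\}$, and write $z=\Pi(w)$ with $w\in\Sigma$. Applying \eqref{eq:hole} to $w$ and to $\Phi^{-1}(w)$ gives $|w|>7$ and $|w-L|>7-\eta$. So $w,w+1\in V$, and $g$ is holomorphic near $z$. The singularities at $0$ and $\sigma$ are removable.

As $\im W\to+\infty$ we have $Q^{-1}TQ(W)=W+1+o(1)$ and $\tau(W)\sim e^{2\pi iW/L}/L$. Thus $\psi^{-1}g\psi(\zeta)/\zeta\to e^{2\pi i/L}$ as $\zeta\to0$. Since $\psi(\zeta)/\zeta$ has a finite nonzero limit, $g'(0)=e^{2\pi i/L}$.

Now let $(u,\theta)$ be an affine function of $t\in\C$, and fix an allowed value $t_0$. We use a standard argument from quasiconformal surgery; compare \cite{bf}. For $W$ in the interior of $S$, both $Q_t(W)$ and $\Pi_t(Q_t(W))=\psi_t(\tau(W))$ are holomorphic in $t$. On the open set of pairs $(t,w)$ with $w$ interior to $\Sigma_t$, the function $\Pi_t(w)$ is jointly continuous and holomorphic in $w$. Hence $\partial_w\Pi_t(w)$ is jointly continuous there. For $w=Q_{t_0}(W)$ write
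\[
\Pi_t(w)-\Pi_{t_0}(w)=\bigl[\psi_t(\tau(W))-\psi_{t_0}(\tau(W))\bigr]-\bigl[\Pi_t(Q_t(W))-\Pi_t(Q_{t_0}(W))\bigr].
\]
After division by $t-t_0$, each bracket has a limit as $t\to t_0$. It follows that $\Pi_t(w)$ is jointly holomorphic on that open set.

Since $L>1$, there is a point $w_0$ with large imaginary part such that $w_0$ and $w_0+1$ are interior to $\Sigma_{t_0}$ and $z_0=\Pi_{t_0}(w_0)\in D_r$. Then $g_t(z)$ is jointly holomorphic near $(t_0,z_0)$. The univalent maps $g_t|_{D_r}$ form a normal family, so by Vitali's theorem they depend continuously on $t$. For a small closed contour near $t_0$, the holomorphic function $z\mapsto\oint g_t(z)\,dt$ vanishes near $z_0$, and hence on $D_r$. Morera's theorem completes the proof of (a).

\emph{Proof of} (b). The bound on $\sigma$ follows from \eqref{eq:psi}. The lower part of $\Sigma$ is a half-strip whose sides are identified by $w\mapsto w+L+\theta$, and $\Pi$ is holomorphic near it. Therefore $\exp(-2\pi iw/(L+\theta))$ defines a holomorphic coordinate centered at $\sigma$. In this coordinate $T$ acts by the stated multiplication.

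\emph{Proof of} (c). The set $O=\{w:e^{2\pi iw}\in\Gamma\}$ lies in $\{\im w>1\}$, and it is a single orbit of the group generated by $T$ and $\Phi$. For $w\in O$ we have $\Phi^p(w)=w+q$ for an integer $q$ with $|q-pL|\le\eta p$. By minimality of $p$, the pairs $(j,k)$ with $\Phi^j(w)=w+k$ are the multiples of $(p,q)$. Hence $\Gamma^\sharp=\Pi(O)$ is a cycle of $g$ of period $q$.

Take $w\in O\cap\Sigma$. If $\Gamma^\sharp\subset D_r$, then $w\in V$, and $\Pi$ conjugates the germ of $\Phi^{-p}T^q$ at $w$ holomorphically to $g^q$. The exponential map conjugates the same germ to $f^{-p}$. Finally, if $|\xi|\le e^{-s}$ on $\Gamma$ and $s\ge L+2\pi$, then $W=Q^{-1}(w)$ satisfies $2\pi\im W\ge s-1\ge L$. Therefore
\[
|\tau(W)|\le\frac1{L(e^{(s-1)/L}-1)}\le\frac2L\,e^{-(s-1)/L}\le\min\Bigl(1,\frac{2e}L\,e^{-s/L}\Bigr),
\]
and \eqref{eq:psi} gives the required bound on $\Gamma^\sharp=\Pi(O\cap\Sigma)$.

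\emph{Proof of} (d). The preimage $O$ of such a cycle under $\Pi$ is an orbit of the group generated by $T$ and $\Phi$. Its points satisfy $\Phi^p(w)=w+q$ for some $p,q\ge1$. By \eqref{eq:hole} and $T$-invariance, $O$ avoids the band $\{|\im w|\le2\}$. As $\Phi$ changes imaginary parts by at most $\eta$, the orbit lies on one side of the band. On the lower side we would get $p(L+\theta)=q$, which is excluded. So $O$ lies on the upper side, and projects to a cycle $\Gamma$ as in (c).

\emph{Proof of} (e). Mark a second set of data, with the same $L$, by tildes. A holomorphic conjugacy from $f$ to $\tilde f$ lifts to a univalent map $H(w)=w+b+o(1)$ on some upper half-plane, commuting with $T$. The function $H\Phi-\tilde\Phi H$ takes integer values and tends to $0$ at the upper end. Thus $H\Phi=\tilde\Phi H$ for large $\im w$.

It follows that $h(\Pi(w))=\tilde\Pi(H(w))$, for $w\in\Sigma$ with $\im w$ large, defines a map $h$ on a punctured neighborhood of $0$. By equivariance, this identity holds sufficiently high in any vertical strip of finite width. Sufficiently high in such a strip, $\Pi$ and $\tilde\Pi$ are also holomorphic, by the argument used for $V$. So $h$ is holomorphic, tends to $0$ at $0$, and satisfies $hg=\tilde gh$. The same construction applied to $H^{-1}$ gives its inverse.
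\end{proof}

We now iterate this step along the continued fraction expansion of $\alpha$.

\begin{proof}[Proof of Proposition \ref{prop:family}]
Let $\varepsilon,r,C$ be as in Lemma \ref{lem:step}. For $0<\delta<r/2$ define $R_L(u,\theta)\in\mathcal B$ by
\[
R_L(u,\theta)(\xi)=\frac1{2\pi i}\log\frac{g_{L,u,\theta}(\delta\xi)}{e^{2\pi i/L}\,\delta\xi}.
\]
The univalent maps of $D_r$ that fix $0$ with derivative of modulus one form a compact family. By the Schwarz lemma, we can therefore fix an absolute constant $\delta$ such that $\|R_L(u,\theta)\|\le\varepsilon/4$ whenever $\|u\|,|\theta|<2\varepsilon$. Part (a) of the lemma and the Cauchy estimates then give
\[
\|R_L(u,\theta)-R_L(u',\theta')\|\le\tfrac14\max(\|u-u'\|,|\theta-\theta'|)
\]
whenever $\|u\|,\|u'\|,|\theta|,|\theta'|\le\varepsilon$.

By the contraction principle, for each $\bt\in(\overline{D_\varepsilon})^\N$ there is a unique sequence $(u_n)$ in the closed $\varepsilon$-ball of $\mathcal B$ such that
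\[
u_n=R_{L_n}(u_{n+1},\theta_n)\qquad\text{for all }n.
\]
Each $u_n$ depends only on $(\theta_k)_{k\ge n}$. It does so continuously, since the displayed estimate gives $\|u_n-u_n'\|\le\sum_{k\ge n}4^{n-k-1}|\theta_k-\theta'_k|$. Put
\[
g_n=g_{L_n,u_{n+1},\theta_n},\qquad g_\bt=g_0,
\]
and let $\sigma_n$ be the second fixed point of $g_n$. We have
\[
g_n(\delta\xi)/\delta=\xi\exp\bigl(2\pi i(\alpha_n+u_n(\xi))\bigr).
\]
In particular $\bt\mapsto g_\bt$ is a continuous map into $\G_\alpha$, and (1) holds. Since $\alpha_{n+1}\equiv L_n\pmod1$, the map $f$ from which $g_n$ is constructed is $\xi\mapsto g_{n+1}(\delta\xi)/\delta$.

If $\theta_n=\theta_n'$ for all $n\ge m$, then the two towers have the same map at level $m$. Applying Lemma \ref{lem:step}(e) $m$ times proves (2).

Assume from now on that $\bt$ is admissible. Put $\Gamma_{n,n}=\{\sigma_n\}$ and, for $k<n$, put $\Gamma_{k,n}=(\delta^{-1}\Gamma_{k+1,n})^\sharp$ as long as this is defined. Thus $\Gamma_{k,n}$ is a cycle of $g_k$. If all these cycles are defined and lie in $D_r$, let $C_n(\bt)=\Gamma_{0,n}$. Parts (b) and (c) of the lemma give (3), and show that the period of $C_n(\bt)$ belongs to
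\[
I_n=\bigl[(1-\eta)^n/\beta_n,\ (1+\eta)^n/\beta_n\bigr].
\]
Note that $\min I_n\to\infty$, because $\beta_n\le2^{-\lfloor n/2\rfloor}$.

By part (d), a cycle of $g_k$ in $D_r\setminus\{0\}$ either is $\{\sigma_k\}$ or comes from a cycle of $g_{k+1}$ in $D_\delta\setminus\{0\}$. If a cycle of $g_0$ can be traced back in this way through $n$ levels, then its period is at least $\min I_n$. So the process stops, and every cycle of $g_0$ in $D_r\setminus\{0\}$ is one of the $C_n(\bt)$.

It remains to find $N$. Define the \emph{depth} of a cycle by $\dep\Gamma=-\log\max_{z\in\Gamma}|z|$, and put $c=1+2\pi+\log(C/\delta)$. A cycle of depth at least $c$ lies in $D_r$. By parts (b) and (c), we have $\dep\Gamma_{n,n}\ge\log L_n-c$. Moreover, if $\dep\Gamma_{k+1,n}\ge cL_k$, then $\Gamma_{k,n}$ is defined and
\begin{equation}\label{eq:depth}
\dep\Gamma_{k,n}\ge\alpha_k\dep\Gamma_{k+1,n}+\log L_k-c.
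\end{equation}
Set
\[
b_j=\beta_j(\log L_j-c),\qquad S_n=\sum_{j\le n}b_j-c\sum_{j<n}\beta_j.
\]
By \eqref{eq:brjuno} and the summability of $(\beta_j)$, we have $S_n\to\infty$. Hence the set $N_0$ of $n\ge1$ with $S_n\ge\max(c,S_0,\dots,S_{n-1})$ is infinite. For $n\in N_0$ and $k<n$, the inequality $S_n\ge S_k$ implies
\begin{equation}\label{eq:record}
\sum_{j=k+1}^nb_j\ge c\beta_k.
\end{equation}
We claim that, for $n\in N_0$ and $k\le n$, the cycle $\Gamma_{k,n}$ is defined and
\[
\beta_k\dep\Gamma_{k,n}\ge\sum_{j=k}^nb_j.
\]
This holds for $k=n$. If it holds for $k+1$, then \eqref{eq:record} gives $\dep\Gamma_{k+1,n}\ge c\beta_k/\beta_{k+1}=cL_k$. Multiplying \eqref{eq:depth} by $\beta_k$ yields the claim for $k$.

In particular $\dep\Gamma_{0,n}\ge S_n\ge c$, and the intermediate cycles also have depth at least $c$. So $C_n(\bt)$ is defined for $n\in N_0$, and its depth tends to infinity. Taking $k=n-1$ in \eqref{eq:record} shows that $\log L_n>c$, so $L_n>2$. Finally let $N\subset N_0$ be an infinite set on which the intervals $I_n$ are pairwise disjoint. It does not depend on $\bt$, and (4) and (5) hold.
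\end{proof}

\section{Growth equivalence and quasiconformal conjugacy}\label{sec:growth}

As in \cite{hl}, two sequences of positive numbers are \emph{growth equivalent} if their ratio is bounded above and away from zero. Let $X=\prod_{k\ge1}[0,k]$. We will construct germs $F_x$, for $x\in X$, with small attracting cycles whose multipliers $\lambda_k(x)$ satisfy
\begin{equation}\label{eq:weights}
\log|\lambda_k(x)|=e^{x_k}\log|\lambda_k(0)|.
\end{equation}
The following proposition says that, in this family, quasiconformal conjugacy is growth equivalence of the weights $-\log|\lambda_k(x)|$.

\begin{proposition}\label{prop:growth}
There is a continuous map $x\mapsto F_x$ from $X$ to $\G_\alpha$ such that $F_x$ and $F_y$ are quasiconformally conjugate if and only if $\sup_k|x_k-y_k|<\infty$.
\end{proposition}

Together with Fact \ref{fact:rosendal} and the appendix, this proves Theorem \ref{thm:qc}.

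\begin{proof}
In Proposition \ref{prop:family} take $\theta_n=(-1)^ni\varepsilon$ for $n\in N$, and $\theta_n=0$ otherwise. Write $F=g_\bt|_{D_r}$ and $C_n=C_n(\bt)$. The attracting cycles of $F$ are exactly the $C_n$ with $n\in N$, and their periods are distinct. For $n\in N$, let $B_n$ be the set of points whose forward orbit stays in $D_r$ and converges to $C_n$. These sets are open and pairwise disjoint. For $z\in D_r$ we have $z\in B_n$ if and only if $F(z)\in B_n$.

For $t\in\R$, the map $s_t(\xi)=\xi|\xi|^{e^t-1}$ is $e^{|t|}$-quasiconformal, and $s_t\circ s_{t'}=s_{t+t'}$. It conjugates multiplication by $\lambda$ to multiplication by $s_t(\lambda)$. Pull back its Beltrami coefficient by a linearizing coordinate at a point of $C_n$, and then by the iterates of $F$. Extending by zero outside $B_n$, we obtain a Beltrami coefficient $\mu_{n,t}$ on $\widehat\C$ with $F^*\mu_{n,t}=\mu_{n,t}$ on $D_r$.

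We choose $n_1<n_2<\cdots$ in $N$ recursively. Let $\varphi_{x,k}$ be the normalized map with coefficient $\sum_{j\le k}\mu_{n_j,x_j}$. We require that, for all $x\in X$, the maps $\varphi_{x,k}$ and $\varphi_{x,k-1}$ be uniformly $2^{-k}$-close in the spherical metric, and likewise their inverses.

Every sufficiently large $n_k\in N$ meets this requirement. Otherwise there would be a sequence of candidates for $n_k$ tending to infinity, and of violating parameters converging to some $x\in X$. Since the sets $B_n$ are disjoint, both sequences of Beltrami coefficients would converge almost everywhere to $\sum_{j<k}\mu_{n_j,x_j}$, with dilatations at most $e^k$. Then both sequences of maps would converge uniformly to $\varphi_{x,k-1}$, and their inverses to its inverse. This is a contradiction.

Thus $\varphi_x=\lim_k\varphi_{x,k}$ is an orientation-preserving homeomorphism of $\widehat\C$, and $\varphi_x^{\pm1}$ depend continuously on $x$. Put
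\[
F_x=\varphi_x\circ F\circ\varphi_x^{-1}\quad\text{on }\varphi_x(D_r).
\]
This is a locally uniform limit of the holomorphic maps $\varphi_{x,k}F\varphi_{x,k}^{-1}$, so it is holomorphic, and it depends continuously on $x$. By Naishul's theorem \cite{naishul}, an orientation-preserving topological conjugacy between holomorphic germs preserves the multiplier of an indifferent fixed point. Hence $F_x\in\G_\alpha$.

Let $\lambda_j(x)$ be the multiplier of the cycle $\varphi_x(C_{n_j})$ of $F_x$. For every $k\ge j$, the corresponding cycle of $\varphi_{x,k}F\varphi_{x,k}^{-1}$ has multiplier $s_{x_j}(\lambda_j(0))$. Passing to the limit gives \eqref{eq:weights}.

If $\sup_k|x_k-y_k|=M<\infty$, then all the maps $\varphi_{y,k}\varphi_{x,k}^{-1}$ are $e^M$-quasiconformal. So is their limit $\varphi_y\varphi_x^{-1}$, which conjugates $F_x$ to $F_y$.

Conversely, let $h$ be a $K$-quasiconformal conjugacy from $F_x$ to $F_y$. For large $j$ it takes $\varphi_x(C_{n_j})$ to an attracting cycle in $\varphi_y(D_r)$ with the same period, which must be $\varphi_y(C_{n_j})$. Both $h$ and $h^{-1}$ are locally H\"older with exponent $1/K$. Comparing the rates at which nearby orbits approach the two cycles, we get
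\[
\frac1K\le\frac{\log|\lambda_j(y)|}{\log|\lambda_j(x)|}\le K.
\]
By \eqref{eq:weights}, $|x_j-y_j|\le\log K$ for all large $j$.
\end{proof}

Each quasiconformal conjugacy class corresponds to a meager set of parameters in $X$. Nevertheless, turbulence shows that countable structures cannot distinguish the generic members of this family, even as partial invariants.

\begin{corollary}\label{cor:turbulence}
Let $I$ be a Borel map from $\G_\alpha$ to a space of countable structures that sends quasiconformally conjugate germs to isomorphic structures. Then the structures $I(F_x)$ are all isomorphic for $x$ in a comeager subset of $X$.
\end{corollary}

\begin{proof}
We use \cite[Theorem 4.3]{hl}. It states that, if the generic object of a Polish groupoid has a dense orbit and somewhere dense local orbits, then every Borel homomorphism from the orbit equivalence relation to that of a Polish $S_\infty$-space maps a comeager set into one orbit. Here a local orbit of $x$ is the set of objects reached from $x$ by composing arrows in a given neighborhood of the identity arrow of $x$.

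The set $X^\circ=\prod_k(0,k)$ is a dense $G_\delta$ in $X$. Consider the groupoid
\[
G=\{(\gamma,x)\in c_0\times X^\circ:x+\gamma\in X^\circ\},
\]
where $(\gamma,x)$ is an arrow from $x$ to $x+\gamma$. It is a $G_\delta$ subset of $c_0\times X^\circ$, and its operations are continuous. Given $(\gamma,x)\in G$, a long finite truncation $\gamma'$ of $\gamma$ is close to $\gamma$, and $(\gamma',x')\in G$ for all $x'$ near $x$. So the source map is open, and hence so is composition. Thus $G$ is a Polish groupoid.

Let $O$ be a convex neighborhood of $x$ in $X^\circ$. Any point of $O$ that differs from $x$ in finitely many coordinates can be reached from $x$ by arbitrarily small steps along a segment in $O$. Such points are dense in $O$. Hence all orbits are dense, and all local orbits are somewhere dense. By Proposition \ref{prop:growth}, the theorem applies to $x\mapsto I(F_x)$.
\end{proof}

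\section{Local orbits and holomorphic conjugacy}\label{sec:local}

In this section $\alpha$ is any irrational number. We show that bounded distance between sequences cannot be encoded by holomorphic conjugacy. As in \cite[Lemma 4.5]{hl}, which adapts an argument of Hjorth \cite{hjorth}, we compare two nearby generic arrows with a common source, and obtain a conjugacy close to the identity. Holomorphy makes this closeness uniform on a fixed disc, so that infinitely many such conjugacies can be composed.

Let $\mathcal H_m$ be the compact set of invertible germs $h$ fixing $0$ such that, for every $n$, the $n$-th coefficients of $h$ and $h^{-1}$ have modulus at most $m^n$. Every invertible germ fixing $0$ belongs to some $\mathcal H_m$. On $\mathcal H_m$, coefficientwise convergence implies uniform convergence on $D_{1/(2m)}$. Each element of $\mathcal H_m$ maps $D_{1/(4m^2)}$ into $D_{1/(2m)}$.

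\begin{proof}[Proof of Theorem \ref{thm:strict}]
Holomorphic conjugacy is $K_\sigma$ by the appendix. Let $Z=\prod_{k\ge2}\Z/k\Z$. Write $xEy$ if the distances between $x_k$ and $y_k$ in the cyclic graphs $\Z/k\Z$ are bounded. This is a $K_\sigma$ equivalence relation. Suppose that $x\mapsto f_x$ is a Borel map from $Z$ to $\G_\alpha$ taking $E$-equivalent points to holomorphically conjugate germs. We will find two inequivalent points whose germs are conjugate.

Let $K=\prod_{k\ge2}\{0,1\}\subset Z$, and regard $(\gamma,x)\in K\times Z$ as an arrow from $x$ to $x+\gamma$. Let $A_m$ be the set of arrows for which some $h\in\mathcal H_m$ satisfies $h\circ f_x=f_{x+\gamma}\circ h$. The set of such $h$ is compact. By \cite[Theorem 18.18]{kechris}, $A_m$ is Borel, and there is a Borel choice $h(\gamma,x)$ of such a germ on $A_m$. The sets $A_m$ cover $K\times Z$. So we can fix $m$ such that $A_m$ is comeager in a nonempty open set $O$, defined by prescribing the coordinates $k<k_0$ of $\gamma$ and of $x$.

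Choose a dense $G_\delta$ set $Z_0\subset Z$ on which $x\mapsto f_x$ is continuous, and a compatible complete metric $d$ on $Z_0$. Choose a set $A\subset A_m\cap O$, comeager in $O$, such that:
\begin{itemize}
\item $h$ is continuous on $A$;
\item if $(\gamma,x)\in A$, then $x+\gamma\in Z_0$, and $\gamma_k=0$ for infinitely many $k$;
\item $A$ is invariant under changing finitely many coordinates $k\ge k_0$ of $\gamma$ and of $x$.
\end{itemize}
The last condition is arranged by intersecting countably many homeomorphic images of a set with the first two properties.

Fix $(\gamma,x^0)\in A$, and put $\rho=1/(4m^2)$. Let $e_k$ be the $k$-th unit vector of $Z$, and let $J=\{k\ge k_0:\gamma_k=0\}$. If $(\gamma,x)\in A$ and $k\in J$, then
\[
p(x,k)=h(\gamma+e_k,x)\circ h(\gamma,x)^{-1}
\]
is holomorphic on $D_\rho$, and conjugates $f_{x+\gamma}$ to $f_{x+\gamma+e_k}$. For fixed $x$ and $j$, the arrows $(\gamma,x+je_k)$ and $(\gamma+e_k,x+je_k)$ belong to $A$, and converge to $(\gamma,x)$ as $k\to\infty$ in $J$. Hence $p(x+je_k,k)$ converges to the identity uniformly on $D_\rho$.

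Using the Schwarz lemma, we can therefore choose $k_1<k_2<\cdots$ in $J$ recursively, with $k_n\ge2n$, so that the points $x^n=x^{n-1}+ne_{k_n}$ satisfy
\[
d(x^n+\gamma,x^{n-1}+\gamma)<2^{-n}
\]
and
\[
|p(x^{n-1}+je_{k_n},k_n)(z)-z|\le\frac{|z|}{n2^{n+1}}\qquad(z\in D_\rho,\ 0\le j<n).
\]
The points $x^n+\gamma$ converge to some $y\in Z_0$. At coordinate $k_n$, the distance between $y$ and $x^0+\gamma$ is $n$. So these two points are not $E$-equivalent.

Let $P_n$ be the composition, in order, of the maps chosen in the first $n$ stages. Then
\[
P_n\circ f_{x^0+\gamma}=f_{x^n+\gamma}\circ P_n.
\]
The relative errors of all these maps add up to at most $1/2$, and $e^{1/2}<2$. Consequently the maps $P_n$ are defined on $D_{\rho/2}$, and converge uniformly there to a holomorphic map $P$ with $P(0)=0$ and $P'(0)\ne0$. Since $f_{x^n+\gamma}\to f_y$ coefficientwise, we get $P\circ f_{x^0+\gamma}=f_y\circ P$.

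Thus $E$ is not Borel reducible to holomorphic conjugacy, which is therefore not complete. The last assertion of the theorem follows from Theorem \ref{thm:qc}.
\end{proof}

\section*{Appendix}

We verify the upper bounds that were used above.

\begin{proposition*}
Holomorphic and quasiconformal conjugacy are $K_\sigma$ subsets of $\G_\alpha\times\G_\alpha$.
\end{proposition*}

\begin{proof}
The set of $(f,g,h)\in\mathcal K_m\times\mathcal K_m\times\mathcal H_m$ with $h\circ f=g\circ h$ is compact, because each coefficient of either side is a polynomial in the coefficients of $f,g,h$. Holomorphic conjugacy is the union of the projections of these sets.

A quasiconformal germ fixing $0$ agrees near $0$ with a normalized quasiconformal homeomorphism of $\widehat\C$; see \cite[Section II.8]{lv}. For integers $m\ge1$ and $l\ge2m$, consider the triples $(f,g,h)$ such that $f,g\in\mathcal K_m$, the map $h$ is normalized and $m$-quasiconformal,
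\[
h(\overline{D_{1/l}})\subset\overline{D_{1/(2m)}},\qquad\text{and}\qquad h\circ f=g\circ h\text{ on }D_{1/l}.
\]
Convergence in $\mathcal K_m$ implies uniform convergence on $\overline{D_{1/(2m)}}$, so these triples form a compact set. Quasiconformal conjugacy is the union of the projections of these countably many sets.
\end{proof}

\end{document}
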